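\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\calA{\mathscr{A}}
\def\calB{\mathscr{B}}
\def\calF{\mathscr{F}}
\def\calH{\mathscr{H}}
\def\calP{\mathscr{P}}
\def\bConf{\overline{C}}
\def\wM{\widetilde{M}}
\def\wz{\widetilde{z}}
\def\wLambda{\widehat{\Lambda}}
\def\ve{\varepsilon}
\def\an{\mathfrak{a}}
\def\Tr{\mathrm{Tr}}
\def\lk{\mathrm{lk}}
\def\sign{\mathrm{sign}\,}

\begin{document}

\title[Perturbative invariants with arbitrary holonomies]{Perturbative invariants of 3-manifolds with holonomies in an arbitrary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, a perturbative invariant is constructed for a closed oriented 3-manifold with a homomorphism from its fundamental group to an arbitrary group. No assumption on Betti numbers or acyclicity is needed. For $b_1=1$, it specializes to Watanabe's Morse homotopy invariant. We prove a surgery formula in all degrees and deduce that Watanabe's invariant gives nontrivial finite type invariants in every positive even degree. We also deduce that Garoufalidis and Levine's surjection from $\pi_1N$-colored graphs is an isomorphism in any given degree if $N$ is hyperbolic with large injectivity radius. We show that it has a kernel for every non-hyperbolic $N$ with infinite fundamental group.
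\end{abstract}
\maketitle

\section{Introduction}

Fukaya \cite{Fu} found a Morse theoretic counterpart of the 2-loop term of Chern--Simons perturbation theory (\cite{AS,Ko}), in which one counts graphs made of gradient lines. Watanabe extended the count to all trivalent graphs, first for homology spheres (\cite{Wa1}) and then for closed oriented 3-manifolds $M$ with $b_1(M)=1$ (\cite{Wa2}). The latter invariant $\wz_{2k}$ lies in Garoufalidis and Rozansky's space $\calA_{2k}(\wLambda)$ of graphs colored by $\wLambda=\Q(t)$ (\cite{GR}), and its construction rests on the acyclicity of $M$ over $\wLambda$. It was expected in \cite{Wa2} that $\wz_{2k}$ yields many nontrivial finite type invariants.

In this paper, we construct an invariant $Z_n$ for every closed oriented 3-manifold $M$ and every homomorphism from $\pi_1M$ to a group $G$ (Theorem~\ref{thm:inv}). Edges are colored by the group ring, and nothing is inverted. The invariant is a homology class in a complex of graphs with legs. If $M$ is acyclic over a ring $R$, a trace takes it to an invariant in the space of $R$-colored trivalent graphs. This covers all $M$ with $b_1(M)\geq1$ and nonzero Alexander polynomial, and for $b_1(M)=1$ it recovers $\wz_{2k}$ (Theorem~\ref{thm:morse}).

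Because acyclicity is not required, the propagator may be supported near the diagonal. This leads to a short proof of a surgery formula in all degrees (Theorem~\ref{thm:surgery}). It follows that the expectation of \cite{Wa2} holds for every $k$, although inverting $1-t$ loses much information (Theorem~\ref{thm:z}).

The invariant before the trace is strictly finer. For a closed 3-manifold $N$, Garoufalidis and Levine \cite{GL} defined a surjection $\psi_n$ from $\pi_1N$-colored graphs to the $n$-th graded quotient of a finite type filtration. It is an isomorphism over $\Q$ for $N=S^3$ (\cite{Le,KT}). Kodani and Watanabe \cite{KoW} suggest a similar result for general $N$, and study the 2-loop part for spherical $N$. We prove that $\psi_2$ is an isomorphism for all hyperbolic $N$, and that so is $\psi_n$ if the injectivity radius is large in terms of $n$. We also prove that $\psi_6$ is not injective for any non-hyperbolic $N$ with infinite fundamental group (Theorem~\ref{thm:GL}). In particular, the isomorphism for $N=T^3$ announced in \cite{Wa3} does not hold. We do not decide whether $\psi_n$ is injective for all $n$ for a fixed hyperbolic $N$. In all degrees we prove this only for graphs whose holonomy groups are free. Spherical $N\neq S^3$ are not treated.

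Several ingredients come from earlier work. Configuration space integrals for acyclic local systems are studied in \cite{AS,BC,CS}. Treating cohomology by graphs with legs and a master equation is the Batalin--Vilkovisky method, used for trivial coefficients in \cite{CM,Ia,CW}. The vanishing arguments for faces are Kontsevich's \cite{Ko}, and the correction term follows Watanabe and Shimizu \cite{Wa1,Sh}. The surgery formula is modeled on those of Kuperberg--Thurston \cite{KT} and Lescop \cite{Les2,Les3}, which concern rational homology spheres and knots in them. Obstructions from tori appear for knot invariants in \cite{Ka}, and relations from closed surfaces appear in \cite{Ga}. For $b_1=1$ there are also equivariant invariants of Ohtsuki \cite{Oh} and Lescop \cite{Les1}, with other targets. We do not compare them with $Z_n$.

\section{Preliminaries}

Throughout, $M$ is a closed, connected, oriented 3-manifold, and $\bConf_n(M)$ is the compactified configuration space of \cite{AS,Ko}. The boundary of $\bConf_2(M)$ is the unit tangent bundle. Signs follow the Koszul rule.

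\subsection{Pairings}

Let $G$ be a group. Let $R$ be an $\R$-algebra with an anti-involution $r\mapsto\bar r$ and a homomorphism $G\to R^\times$ such that $\bar g=g^{-1}$. The main example is $R=\R G$. Let $(V,\partial)$ be a bounded chain complex of projective left $R$-modules. A {\it pairing} of degree $k$ is an $\R$-bilinear map $h:V\times V\to R$ that vanishes unless $|v|+|w|=-k$ and satisfies
\[ h(rv,w)=r\,h(v,w),\qquad h(w,v)=(-1)^{|v||w|}\,\overline{h(v,w)}. \]
Pairings form a complex under $\delta h=-(-1)^kh\circ\partial$, where $\partial$ acts on $V\otimes V$. A {\it target} is such a $V$ together with a $\delta$-closed pairing $b$ of degree $-1$.

\subsection{Graphs with legs}

We consider finite uni-trivalent graphs with a trivalent vertex in each component. An edge with a univalent end is called a {\it leg}. The words {\it edge} and {\it vertex} are reserved for the other edges and the trivalent vertices. Vertices are cyclically oriented, edges are oriented and colored by $R$, and legs are ordered and colored by $V$. The degree of a graph is the sum of the degrees of its legs. Let $\calB_n(V)$ be the real span of such graphs with $n$ vertices, modulo the following relations.
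\begin{enumerate}
\item Linearity in each color, and the Koszul rule for reordering the legs.
\item Reversing an edge replaces its color $r$ with $\bar r$.
\item AS, and IHX along an edge colored by $1$.
\item Holonomy: at a vertex, one may multiply the colors of the legs and outgoing edges by $g\in G$ on the left, and those of the incoming edges by $g^{-1}$ on the right.
\end{enumerate}
The graphs without legs span $\calA_n(R)=\calB_n(0)$. Disjoint union makes $\prod_n\calB_n(V)$ an algebra. For a $\Q$-algebra such as $\wLambda$, we define $\calA_n$ in the same way over $\Q$.

For a pairing $h$, let $\Delta_h$ be the following sum over all unordered pairs of legs. Move the two legs, colored by $v$ and $w$, to the front, and glue them into an edge from the first to the second, colored by $h(v,w)$. This respects the relations. The operators $\Delta_h$ commute in the graded sense, and $[\partial,\Delta_h]=\Delta_{\delta h}$, where $\partial$ acts on the legs as a derivation. So for a target $(V,b)$, the operator $D=\partial+\Delta_b$ has degree $-1$ and $D^2=0$. We put
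\[ \calH_n(V)=H_0(\calB_n(V),D)\Big/\sum_h\mathrm{Im}\,\Delta_h, \]
where $h$ runs over the closed pairings of degree $0$. Note that $\calH_n(0)=\calA_n(R)$.

\subsection{Markings and propagators}

Let $\wM\to M$ be the principal $G$-covering given by a homomorphism $\rho:\pi_1M\to G$. A $V$-valued form on $M$ is an equivariant $V$-valued form on $\wM$. An $R$-valued form on $M\times M$ or $\bConf_2(M)$ is a form on the $(G\times G)$-covering with $\omega(gx,g'y)=g\,\omega(x,y)\,g'^{-1}$. Locally, all forms take values in finite dimensional subspaces. Near the diagonal we use nearby lifts, so that real forms are also $R$-valued. We call $\omega$ {\it skew} if $\omega(y,x)=-\overline{\omega(x,y)}$.

An {\it angular form} on the sphere bundle of an oriented rank 3 vector bundle over $B$ is a closed real 2-form that is odd under the antipodal map and has fiber integral $1$. The odd part of the cohomology of the sphere bundle is $H^{*-2}(B;\R)$. Hence angular forms exist, two of them differ by $d$ of an odd 1-form, and one given over $\partial B$ extends over $B$.

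Let $(V,b)$ be a target, and let $p\in\bigoplus_j\Omega^j(M;V_{j-1})$ satisfy $(d+\partial)p=0$. Thus $p$ is odd. A {\it propagator} for $p$ is a skew $R$-valued 2-form $\omega$ on $\bConf_2(M)$ such that
\begin{equation}\label{eq:prop}
d\omega=-b(p(x),p(y)),\qquad \omega|_{\partial\bConf_2(M)}=\sigma+\kappa,
\end{equation}
where $\sigma$ is an angular form and $\kappa$ is an $R$-valued form pulled back from $M$. The forms $\sigma$ and $\kappa$ are determined by $\omega$, and $\bar\kappa=-\kappa$, $d\kappa=-b(p(x),p(x))$.

Integration of $p$ over simplices gives a chain map $C_{*+1}(M;R)\to V$. If this is a homotopy equivalence and $p$ has a propagator, we call the cohomology class of $p$ a {\it marking} of $(M,\rho)$ by $V$.

\begin{Lem}\label{lem:qis}
If $p$ represents a marking, then $h\mapsto h(p(x),p(y))$ is a quasi-isomorphism from the pairings to the skew forms on $M\times M$.
\end{Lem}
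\begin{proof}
The cellular cochains of $M\times M$ with coefficients in $R$ are the sesquilinear forms on $C_*(M;R)$. Our map followed by integration over the product cells is the pullback along a homotopy equivalence. Apply de Rham's theorem and take the skew parts.
\end{proof}

For $R=\R G$, we define a target by compactly supported forms:
\[ (V_M)_j=\Omega_c^{2-j}(\wM),\qquad \partial=d,\qquad b(v,w)=\pm\sum_{g\in G}\Bigl(\int_{\wM}v\wedge gw\Bigr)g. \]
A partition of unity on $M$ shows that these modules are projective. The universal sign $\pm$ is fixed in the next proof.

\begin{Lem}\label{lem:local}
\begin{enumerate}
\item For every $(M,\rho)$, Poincar\'e duality is a marking by $V_M$. For small $\ve>0$ it has a representative $p$ with a propagator $\omega$ as follows. The values of $p(x)$ are supported within distance $\ve$ of $x$, and $\omega$ is real and supported where $\mathrm{dist}(x,y)<3\ve$.
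\item If $C_*(M;R)$ is acyclic, then $p=0$ is a marking by $V=0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Pull an angular form back to a thin collar of $\partial\bConf_2(M)$ and cut it off, to get a skew real form $\omega_0$. Then $d\omega_0$ is, up to sign, a Thom form of the diagonal. In case (2) we have $H^*(M\times M;R)=0$, so adding a smooth skew form makes $\omega_0$ closed.

For (1), take a fine triangulation. For each simplex $s$ of $\wM$, let $w_s$ be its smooth Whitney form, and let $u_s\in V_M$ be the de Rham regularization of the current $s$. Both are chosen equivariantly and supported near $s$. With signs depending on $\dim s$, the form $p=\sum_s\pm w_s\otimes u_s$ is closed and induces the duality map $s\mapsto\pm u_s$. The closed 3-form $b(p,p)$ is real and supported in the $2\ve$-neighborhood of the diagonal. Its integral over $\{x\}\times M$ is $\pm1$, because $\int u_s=1$ for a vertex $s$ and the $u_s$ of the 3-simplices add up to $\pm1$. We choose the sign of $b$ so that $b(p,p)+d\omega_0$ has fiber integral zero. By the Thom isomorphism, this form has a skew primitive $\omega_1$ supported in the $3\ve$-neighborhood. Put $\omega=\omega_0-\omega_1$.
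\end{proof}

\section{Perturbation theory with holonomies in $G$}

\subsection{The generating series}

Let $\mathsf{Y}(u,v,w)$ be the graph with one vertex and three legs, and put $Y(x)=\frac16\mathsf{Y}(p(x),p(x),p(x))$. On $\bConf_n(M)$ we consider
\[ \Phi_n=\exp(\Delta_\omega)\bigl(Y(x_1)\cdots Y(x_n)\bigr). \]
Here the $p(x_i)$ are treated as odd symbols, and $\Delta_\omega$ glues two legs $p(x_i)$, $p(x_j)$ into an edge. The edge is colored by $\omega(x_i,x_j)$ if $i\neq j$, and by $\kappa(x_i)$ if $i=j$. This is consistent because $\omega$ is skew. Thus $\Phi_n$ is a sum over the partial matchings of $3n$ half-edges. By the Holonomy relation it does not depend on the lifts of the $x_i$, so it is an ordinary $\calB_n(V)$-valued form. We have
\begin{equation}\label{eq:closed}
(d+D)\Phi_n=0.
\end{equation}
Indeed, $d+\partial$ kills the legs and replaces one $\omega$ with $d\omega$, while $\Delta_b$ creates one edge colored by $b(p,p)$. These terms cancel by (\ref{eq:prop}). We define
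\[ I(p,\omega)=\sum_{n\geq0}I_n,\qquad I_0=1,\qquad I_n=\frac1{n!}\int_{\bConf_n(M)}\Phi_n\in\calB_n(V). \]
Each $I_n$ has degree $0$.

\subsection{The anomaly}

Let $E\to B$ be an oriented rank 3 bundle with an angular form $\sigma$. For $m\geq2$, let $S_m(E)\to B$ be the compactified bundle of configurations of $m$ points in the fibers, modulo translations and dilations. Define $\Psi_m$ on $S_m(E)$ like $\frac1{m!}\Phi_m$, with three changes. An edge from $i$ to $j$ carries the pullback $\sigma_{ij}$ of $\sigma$ by the direction of $x_j-x_i$, self-loops are omitted, and all remaining legs carry one and the same odd symbol. Let $\alpha_m(\sigma)$ be the fiber integral of $\Psi_m$. The orientation of the fiber will be fixed in (\ref{eq:stokes}). Put $\alpha=\sum_m\alpha_m$.

\begin{Lem}\label{lem:face}
Only connected graphs without legs contribute to $\alpha(\sigma)$. It is a closed 4-form, and its class is $p_1(E)\beta$ for a universal series $\beta$ of graphs colored by $1$.
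\end{Lem}
\begin{proof}
If a graph is disconnected, translating one component does not change the directions of the edges. So its form is annihilated by a nonzero vertical vector and has fiber integral zero. The same holds if $m\geq3$ and some vertex meets only one edge, by sliding the vertex along that edge. Suppose that a vertex $i$ meets exactly two edges, leading to $j$ and $k$, where possibly $j=k$. The involution $x_i\mapsto x_j+x_k-x_i$ reverses the orientation of the fiber and exchanges $\sigma_{ji}$ and $\sigma_{ik}$, so the integral again vanishes. The only remaining graph with legs is the tree with two vertices. Its four legs carry the same odd symbol, so the three terms of IHX are equal and the graph is zero.

A graph without legs gives a form of degree $3m-(3m-4)=4$. On a face of $S_m(E)$ where a proper subset collapses, the first assertion leaves only disconnected graphs. Hence $d\alpha=0$ by Stokes' theorem. Two angular forms are the ends of an angular form over $[0,1]\times B$, and $\alpha$ is natural under pullback. So $[\alpha]$ is a characteristic class, and $H^4(BSO(3);\R)=\R p_1$.
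\end{proof}

As in \cite{Sh,Wa2}, choose a compact connected oriented 4-manifold $W$ with $\partial W=M$ and $\chi(W)=0$. Let $T^vW$ be the complement of a nowhere zero vector field that points outward along $M$. Extend $\sigma$ to an angular form $\sigma_W$ for $T^vW$, and put
\[ \an(\sigma)=\int_W\alpha(\sigma_W)-3\beta\,\sign W. \]
Two sets of choices glue to a closed 4-manifold. So Lemma~\ref{lem:face}, the signature theorem and Novikov additivity show that $\an(\sigma)$ depends only on $(M,\sigma)$.

\subsection{The invariant $Z_n$ and its trace}

\begin{Thm}\label{thm:inv}
Let $(M,\rho)$ be marked by a target $(V,b)$. Then $I(p,\omega)$ is a $D$-cycle, and
\[ Z(M)=\sum_nZ_n(M)=\bigl[e^{-\an(\sigma)}I(p,\omega)\bigr]\in\prod_n\calH_n(V) \]
is an invariant of the oriented diffeomorphism type of $M$ with its $G$-covering and marking.
\end{Thm}

By Lemma~\ref{lem:local}(1), this applies to every $(M,\rho)$, with $V=V_M$. Different manifolds are compared by marking them with the same target, as in \S\ref{ss:surgery} and \S\ref{ss:GL}.

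If $C_*(M;R)$ is acyclic, then Lemma~\ref{lem:local}(2) gives an invariant $Z_n^R(M)\in\calA_n(R)$ of $(M,\rho)$ alone. It is determined by $Z_n(M)\in\calH_n(V_M)$, as follows. The complex $R\otimes_{\R G}V_M$ is contractible, so on it $b=\delta h$ for a pairing $h$ of degree $0$. This $h$ plays the role of Fukaya's combinatorial propagator. Since $\partial e^{\Delta_h}=e^{\Delta_h}D$, the part of $e^{\Delta_h}$ without legs is a chain map to $\calA_n(R)$. Every closed pairing is now exact, and so acts trivially on homology. We obtain
\[ \Tr:\calH_n(V_M)\to\calA_n(R). \]
We have $e^{\Delta_h}I(p,\omega)=I(p,\omega+h(p,p))$, and $\omega+h(p,p)$ is a propagator for $p=0$. Therefore $\Tr\,Z_n(M)=Z_n^R(M)$.

For example, if $b_1(M)=r\geq1$ and the Alexander polynomial of $M$ is nonzero, then $M$ is acyclic over $R=\R\otimes_\Q\Q(t_1,\ldots,t_r)$.

\begin{Thm}\label{thm:morse}
Let $b_1(M)=1$ and $R=\R\otimes_\Q\wLambda$. Then the invariant $\wz_{2k}$ of \cite{Wa2} is the connected part of $\Tr\,Z_{2k}(M)$, multiplied by a nonzero constant that depends only on $k$.
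\end{Thm}

\subsection{The surgery formula}\label{ss:surgery}

A {\it null surgery} replaces a rational homology handlebody $A\subset M$ with $\rho(\pi_1A)=1$ by a rational homology handlebody $A'$. We require that $\partial A'=\partial A$, and that the maps from $H_1(\partial A;\R)$ to $H_1(A;\R)$ and $H_1(A';\R)$ have the same kernel. The covering is extended trivially over $A'$. Choose a lift of $A$ and closed 2-forms $z_j\in(V_M)_0$ supported in it that represent a basis of $H_1(A;\R)$. Let $\theta^j$ be the dual basis of $H^1(A;\R)=H^1(A'\cup-A;\R)$, and put
\[ T(A,A')=\frac16\sum_{j,k,l}\Bigl(\int_{A'\cup-A}\theta^j\theta^k\theta^l\Bigr)\mathsf{Y}(z_j,z_k,z_l). \]
Surgery on a Y-graph with leaves in $\mathrm{Ker}\,\rho$ is an example. In that case $A'\cup-A$ is a 3-torus, and $T(A,A')$ is $\pm\mathsf{Y}$ of the three leaves (see \cite[Ch.~18]{Les3}).

\begin{Thm}\label{thm:surgery}
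Let $(A_i,A_i')$, $1\leq i\leq m$, be disjoint null surgeries in $M$, and put $T_i=T(A_i,A_i')$. For $S\subset\{1,\ldots,m\}$, let $M_S$ be the result of the surgeries in $S$. Then $M_S$ has a natural marking by $V_M$, and
\[ \sum_S(-1)^{|S|}Z_n(M_S)=\begin{cases}0&\text{if $n<m$,}\\ \pm[T_1\cdots T_m]&\text{if $n=m$.}\end{cases} \]
\end{Thm}

Suppose that all the legs are boundaries. For $z=\partial s$, the element $\lk(z,z')=-b(s,z')$ is the equivariant linking number, up to a universal sign. Replace one leg $z$ with $s$ and apply $D$. This shows that the graph is homologous to the sum of all ways of gluing $z$ to another leg $z'$, with color $\lk(z,z')$. Repeating this, we get
\begin{equation}\label{eq:wick}
[T_1\cdots T_m]=\bigl[\text{sum of all complete gluings of the legs by }\lk\bigr].
\end{equation}
Over a ring for which $M$ is acyclic, (\ref{eq:wick}) always applies. In particular $\wz_{2k}$ is of finite type, of degree at most $2k$, with respect to null surgeries.

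\begin{Thm}\label{thm:z}
\begin{enumerate}
\item Let $k\geq1$. As $M$ runs over the manifolds with $b_1=1$, the sums $\sum_S(-1)^{|S|}\wz_{2k}(M_S)$ for $2k$ null surgeries span an infinite dimensional subspace of $\calA_{2k}(\wLambda)$.
\item A graph colored by powers of $t$ vanishes in $\calA_{2k}(\wLambda)$ if some cycle has nontrivial holonomy. For $k=1$ it always vanishes.
\end{enumerate}
\end{Thm}

\subsection{The filtration of Garoufalidis and Levine}\label{ss:GL}

Let $N$ be a closed connected oriented 3-manifold and $\pi=\pi_1N$. Surgery on a Y-link $L\subset N$ with null-homotopic leaves gives a degree one map $N_L\to N$. In the rational span of the equivalence classes of these maps (\cite{GL}), let $\calF_n$ be spanned by the sums $[N;L]=\sum_{L'\subset L}(-1)^{|L'|}N_{L'}$ with $|L|\geq n$. A trivalent graph colored by elements of $\pi$ can be embedded in $N$ with the prescribed holonomies. Replacing each edge with a Hopf linked pair of leaves turns it into a Y-link. By \cite[Theorem~2]{GL}, this defines a surjection
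\[ \psi_n:\calA_n(\Q\pi)\to\calF_n/\calF_{n+1}. \]
The {\it holonomy group} of a connected $\pi$-colored graph $\Gamma$ is the image of $\pi_1\Gamma\to\pi$. All the relations preserve its conjugacy class. Hence $\calA_n(\Q\pi)=\calA_n^{\rm free}\oplus\calA_n'$, where $\calA_n^{\rm free}$ is spanned by the graphs all of whose components have free (possibly trivial) holonomy groups, and $\calA_n'$ by the others.

\begin{Thm}\label{thm:GL}
\begin{enumerate}
\item Let $N$ be hyperbolic. Then $\mathrm{Ker}\,\psi_n\subset\calA_n'$ for every $n$. If every subgroup of $\pi$ generated by $k$ elements is free, then $\psi_{2k}$ is an isomorphism and $Z_{2k}$ is injective on $\calF_{2k}/\calF_{2k+1}$.
\item If $\pi$ is infinite and $N$ is not hyperbolic, then $\psi_6$ is not injective.
\end{enumerate}
\end{Thm}

The freeness condition always holds for $k=1$. So if $N$ is hyperbolic and $b_1(N)=1$, then $Z_2$ detects all of $\calF_2/\calF_3\cong\calA_2(\Q\pi)$, whereas $\wz_2$ vanishes on it by Theorem~\ref{thm:z}(2).

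\begin{Cor}
$N$ is hyperbolic or spherical if and only if, for each $n$, it has a finite covering for which $\psi_n$ is an isomorphism.
\end{Cor}
\begin{proof}
By \cite{KaW}, a group of isometries of $\mathbb{H}^3$ with $k$ generators is free if the translation lengths of all its nontrivial elements exceed a constant depending only on $k$. So $\psi_{2k}$ is an isomorphism for hyperbolic manifolds of large injectivity radius, and residual finiteness provides such coverings. In the spherical case, use $S^3$ and \cite{Le}. In the other cases, Theorem~\ref{thm:GL}(2) applies to every finite covering.
\end{proof}

\section{Proofs of Theorems~\ref{thm:inv} and \ref{thm:morse}}

\subsection{Invariance under concordance}

A {\it concordance} is a pair $(p,\omega)$ of forms on $[0,1]\times M$ and $[0,1]\times\bConf_2(M)$ that satisfies $(d+\partial)p=0$ and (\ref{eq:prop}). Fiber integration then gives a form $I=I(s)+ds\,J(s)$ on $[0,1]$, and (\ref{eq:closed}) still holds. By Stokes' theorem, $(d+D)I$ is a sum of integrals over the faces of codimension one.

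Consider the face where the points indexed by a set $K$, $|K|=m\geq2$, collapse to a point $x$. Its fiber is $S_m(T_xM)$. An edge between distinct points $i,j$ of $K$ carries $\sigma_{ij}+\kappa(x)$, and a self-loop in $K$ carries $\kappa(x)$. So we may first glue the edges that carry $\sigma_{ij}$, which produces $m!\,\Psi_m$. All further gluings use forms pulled back from the base of the face, and they treat all the legs of $\Psi_m$ alike. By Lemma~\ref{lem:face}, the fiber integral is therefore $\pm m!\,\alpha_m(\sigma)\,\Phi_{n-m}$.

These terms come from graphs in which $K$ is a component without legs. For such graphs $m$ is even and the integral splits as a product, so the sign depends only on $m$. There are $\binom nm$ such faces. We orient the fibers $S_m$ so that the result reads
\begin{equation}\label{eq:stokes}
(d+D)I=(d\an)\,I,\qquad \an(s)=\an(\sigma|_{s=0})+\int_{[0,s]\times M}\alpha(\sigma).
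\end{equation}
Attaching a collar to $W$ shows that $\an(s)=\an(\sigma|_s)$. The 0-form part of (\ref{eq:stokes}) says that $DI(s)=0$. The 1-form part says that
\[ \frac{d}{ds}\bigl(e^{-\an(s)}I(s)\bigr)=D\bigl(e^{-\an(s)}J(s)\bigr). \]
Hence $e^{-\an}I$ is a cycle whose homology class is invariant under concordance.

\subsection{Completing the proof of Theorem~\ref{thm:inv}}

Let $(p,\omega)$ and $(p',\omega')$ be two choices, with $p'-p=(d+\partial)q$. Put $\hat p=p+(d+\partial)(sq)$. By the homotopy formula, $b(\hat p,\hat p)-b(p,p)=d\nu$ for a skew form $\nu$ on $[0,1]\times M\times M$ that vanishes at $s=0$. Then $(\hat p,\omega-\nu)$ is a concordance. So we may assume that $p'=p$.

Write $\sigma'-\sigma=d\lambda_0$ with $\lambda_0$ odd, and extend $\lambda_0$ to a skew form on $\bConf_2(M)$. Then $\omega'-\omega-d\lambda_0$ is closed, and its restriction to the boundary is pulled back from $M$. The forms with this boundary property compute $H^*(M\times M;R)$. Indeed, both their complex and $\Omega^*(M\times M;R)$ map onto the forms on the diagonal, and both kernels compute the cohomology relative to the diagonal. So Lemma~\ref{lem:qis} gives
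\[ \omega'=\omega+d\lambda+h(p,p). \]
Here $h$ is a closed pairing of degree $0$, and $\lambda$ is skew and agrees on the boundary with $\lambda_0$ up to a pullback from $M$. The pair $(p,\omega+d(s\lambda))$ is a concordance. Finally $I(p,\omega')=e^{\Delta_h}I(p,\omega+d\lambda)$, and $e^{\Delta_h}$ induces the identity of $\calH_n(V)$. \qed

\subsection{Proof of Theorem~\ref{thm:morse}}

Take $V=0$ and fix $W$. The connected part of $Z^R_{2k}(M)$ is $F(\omega,\sigma_W)+3\beta_{2k}\sign W$, where
\[ F(\omega,\sigma_W)=(\text{connected part of }I_{2k})-\int_W\alpha_{2k}(\sigma_W). \]
This is a homogeneous polynomial of degree $3k$ in $(\omega,\sigma_W)$. The admissible pairs form an affine space, on which $F$ is a constant $c$ by Theorem~\ref{thm:inv}. For admissible pairs $X_1,\ldots,X_{3k}$ we thus have $F(\sum s_iX_i)=c(\sum s_i)^{3k}$. Compare the coefficients of $s_1\cdots s_{3k}$. It follows that $c$ may be computed by using $X_i$ on the $i$-th edge and averaging over the labellings of the edges.

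We choose the $X_i$ by Morse theory, as Shimizu \cite{Sh} does for homology spheres. Let $\xi$ be a Morse--Smale gradient with a combinatorial propagator $g$ over $\wLambda$, so that $\partial g+g\partial=1$. Let $P(\xi)$ be the 4-chain in $\bConf_2(M)$ that compactifies
\[ \{(x,y)\mid x\text{ flows to }y\text{ along }-\xi\}-\sum_{q,q'}g_{qq'}\,\mathcal{A}_q\times\mathcal{D}_{q'}. \]
Here $\mathcal A_q$ and $\mathcal D_{q'}$ are the ascending and descending manifolds, and each point is weighted by the holonomy of its flow-lines. The two terms are the compact and the separated edges of \cite[\S3]{Wa2}, the latter after the trace. The compactifications are described in \cite{Wa1} and \cite[\S\S6--8]{Sh}, and do not depend on the coefficients.

The faces of broken flow-lines cancel because $\partial g+g\partial=1$. So $\partial P(\xi)$ lies in $\partial\bConf_2(M)$. It consists of the closure of the section $-\xi/|\xi|$, and of the preimage of the 1-chain in which the second term meets the diagonal. For $-\xi$ we use the adjoint of $g$, so that $P(-\xi)$ is obtained from $P(\xi)$ by exchanging $x,y$ and conjugating. The closures of the two sections $\pm\xi/|\xi|$ form a cycle $c(\xi)$ (\cite[\S4.1]{Sh}), and the two 1-chains add up to a cycle (\cite[Lemma~4.1]{Wa2}).

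Choose closed forms dual to these two cycles and supported near them. By Poincar\'e--Lefschetz duality in a small neighborhood of $\frac12(P(\xi)+P(-\xi))$, the resulting boundary form extends to a closed form dual to this relative cycle and supported in that neighborhood. Up to a universal sign, its skew part is a propagator $\omega(\xi)$. In the same way, a generic section $\gamma$ of $T^vW$ extending $-\xi$ gives an extension $\sigma_W(\gamma)$ dual to $\frac12c(\gamma)$.

Take $X_i=(\omega(\xi_i),\sigma_W(\gamma_i))$ for generic $\xi_i$ and $\gamma_i$. Graphs with a self-loop vanish in $\calA_{2k}(\wLambda)$ (see \S\ref{ss:vanish}) and may be ignored. For each other graph, the pullbacks of the $3k$ chains of codimension 2 meet transversally in finitely many points, none of which lies on a lower stratum. If the supports are small enough, the integral is therefore the count of these points with signs and holonomies. Our Koszul sign is the usual rule that orients the vertices of a labelled edge-oriented graph (\cite[\S3.3]{Sh}).

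Expanding the half sums produces the sum over all choices $\pm\xi_i$ that defines $\wz_{2k}$. So, up to one nonzero constant, the two terms of $F$ are the flow-graph count and the anomaly count of \cite{Wa2}. Their relative sign is the same, since both corrections cancel the face of total collapse. The coefficients of $\sign W$ agree as well, since each is characterized by making the result independent of $W$. \qed

\section{Proofs of Theorems~\ref{thm:surgery} and \ref{thm:z}}

\subsection{Modifying the propagator locally}

Take $(p,\omega)$ as in the proof of Lemma~\ref{lem:local}(1), with $\ve$ so small that the $20\ve$-neighborhoods of the $A_i$ are disjoint collar extensions. We treat one surgery $(A,A')$. Write $A^r$ for the open $r$-neighborhood of $A$, and $A'^r$ for the result of the surgery on it. We identify these sets with chosen lifts. Let $E\subset V_M$ consist of the forms supported in $A^{2\ve}$. Then $H_{j-1}(E)=H_j(A;\R)$, and near $A$ the form $p$ takes values in $E$.

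The images of $H^*(A;\R)$ and $H^*(A';\R)$ in $H^*(\partial A;\R)$ coincide. By the K\"unneth formula, $p|_{M\setminus A}$ therefore extends over $A'$ as a closed $E$-valued form $p'$. Its class is unique, because $H^j(A',\partial A')\otimes H_j(A)=0$ for all $j$.

Both $p:C_{*+1}(A)\to E$ and $p':C_{*+1}(A')\to E$ are quasi-isomorphisms, since $H_*(\partial A)$ maps onto $H_*(A)$ and $H_*(A')$ with the same kernel. Consider the complex obtained from the chains of $\wM$ by replacing those over $A$ with $\R G\otimes E$. The chain complexes of both coverings map to it by quasi-isomorphisms, and $p$ and $p'$ factor through it. So $p'$ induces a quasi-isomorphism to $V_M$, and hence a homotopy equivalence.

Put $U=A^{10\ve}$ and $U'=A'^{10\ve}$. If $x\in A^\ve$ and $y\notin A^{5\ve}$, then $\omega(x,y)=0$. If $x\in A'^\ve$ and $y\notin A'^{5\ve}$, then $b(p'(x),p'(y))=0$. Thus, outside a compact subset of $U'\times U'$, the form $\omega$ makes sense after the surgery and satisfies (\ref{eq:prop}) for $p'$.

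Extend $\sigma$ over $A'$. Then extend $\omega$ over $\bConf_2(U')$ to a skew real form $\omega''$ that is a cut-off angular form plus a smooth form. The error $d\omega''+b(p',p')$ is a smooth closed real 3-form with compact support in $U'\times U'$. The homology of $U'$ lies in degrees $0$ and $1$, so
\[ H^3_c(U'\times U';\R)\cong H_3(U'\times U';\R)=0. \]
Subtracting a skew compactly supported primitive gives a propagator for $p'$.

We make these modifications for all $i\in S$, with choices independent of $S$. This gives a marking of $M_S$ and a pair $(p_S,\omega_S)$. The $i$-th surgery changes $p_S$ only on $A_i$, and $\omega_S$ only over $U_i\times U_i$. The form $\omega_S$ vanishes when its two points lie in different sets $U_i$ or $U_i'$. Moreover $\kappa=0$, since $\kappa$ is real and $\bar\kappa=-\kappa$.

\subsection{Completing the proof of Theorem~\ref{thm:surgery}}

On the configurations with no point in $U_i$ or $U_i'$, the integrands for $S$ and $S\cup\{i\}$ coincide. So only the configurations that meet each of the $m$ neighborhoods contribute to $\sum_S(-1)^{|S|}I_n(p_S,\omega_S)$. The sum vanishes for $n<m$. For $n=m$ there is one point in each neighborhood, no edges occur, and the sum is
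\[ (-1)^my_1\cdots y_m,\qquad y_i=\frac16\int_{A_i'\cup-A_i}\mathsf{Y}(\hat p_i,\hat p_i,\hat p_i). \]
Here $\hat p_i$ is the piecewise smooth closed $E_i$-valued form given by $p'$ and $p$.

Under the K\"unneth isomorphism, the class of $\hat p_i$ is $1\otimes[\mathrm{point}]\pm\sum_j\theta^j\otimes z_j$. Hence $y_i$ is $\partial$-homologous to $\pm T_i$ in the complex of graphs $\mathsf{Y}$ with legs in $E_i$. The operator $\Delta_b$ vanishes on products of such graphs, one for each $i$. Indeed $b(E_i,E_j)=0$ for $i\neq j$, and a self-loop with a real color vanishes by AS. So $y_1\cdots y_m$ is $D$-homologous to $\pm T_1\cdots T_m$.

It remains to treat the anomaly. Choose a connected cobordism $X_i$ from $A_i$ to $A_i'$ that is a product along $\partial A_i$. After connected sums with $\mathbb{CP}^2$ and $S^1\times S^3$, we have $\chi(X_i)=\chi(A_i)$. Then the upward vector field on $\partial X_i$ extends without zeros. Extend the angular forms over $X_i$.

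Let $W_S$ be $W$ with a collar $[0,1]\times M$ attached, in which $[0,1]\times A_i$ is replaced by $X_i$ for $i\in S$. The form $\alpha$ vanishes on the product part. By Wall's theorem \cite{Wl}, the failure of additivity of the signature under such a gluing is the Maslov index of three Lagrangians in $H_1(\partial A_i;\R)$. Two of them, those of $A_i$ and $A_i'$, coincide, so the index is zero. Hence
\[ \an(\sigma_S)=\an(\sigma)+\sum_{i\in S}\an_i, \]
where $\an_i$ does not depend on $S$ and its graphs have at least two vertices. Expand
\[ e^{-\sum_{i\in S}\an_i}=\sum_{J\subset S}\prod_{i\in J}(e^{-\an_i}-1). \]
For fixed $J$, the cancellation above applies to the indices outside $J$. So $J$ contributes only graphs with at least $2|J|+(m-|J|)$ vertices. For $n\leq m$ only $J=\emptyset$ remains, and the factor $e^{-\an(\sigma)}$ does not affect the leading term. \qed

\subsection{Proof of Theorem~\ref{thm:z}(2)}\label{ss:vanish}

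We use the following remark. If a graph is unchanged when the color of a certain edge is multiplied by $t^j$, $j\neq0$, whatever that color is, then the graph vanishes, because $1-t^j$ is invertible. In particular a graph with a bridge vanishes, by the Holonomy relations at all the vertices on one side. This includes the graphs with a self-loop.

We show by induction on $\ell$ that a graph vanishes if it has an embedded cycle of length $\ell$ colored by powers of $t$, with holonomy $t^j\neq1$. The other colors may be arbitrary. By Holonomy, we may assume that one edge of the cycle has color $t^j$ and the others have color $1$. Then the $\ell$ half-edges attached to the cycle are linearly ordered. By IHX, transposing two neighbors changes the graph by one with a shorter such cycle. So the order does not matter. Moving the last vertex across $t^j$ rotates the order and multiplies the color of the attached edge by $t^{\pm j}$. The remark applies.

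For $k=1$, only the theta graph $\Theta(1,1,1)$ remains. Put $u(t)=\frac{1+t}{1-t}$, so that $\bar u=-u$. If $t_1t_2t_3=1$, then
\[ u(t_1)u(t_2)+u(t_2)u(t_3)+u(t_3)u(t_1)=-1. \]
By Holonomy, this gives $\Theta(1,1,1)=-3\Theta(1,u,u)$. By IHX, the element $2\Theta(1,u,u)=\Theta(1,u,u)-\Theta(1,u,\bar u)$ is a graph with a bridge, and so it is zero. \qed

\subsection{Proof of Theorem~\ref{thm:z}(1)}

Put $r=k+1$. Choose distinct primes $q_1,\ldots,q_r$, and put $\tau_i=q_i/(q_i-1)$. The numbers $q/(q-1)$, with $q$ prime, are multiplicatively independent, as one sees from the largest prime in a relation. For $v\in\Z^r$ write $\tau^v=\prod\tau_i^{v_i}$. Let $\mathrm{Res}$ be the coefficient of $(x_1\cdots x_r)^{-1}$ in the field $\Q((x_1))\cdots((x_r))$, and let $\vartheta$ be a skew bilinear form on $\Q^r$.

For a connected graph $\Gamma$ with $2k$ vertices, no bridges and colors $f_e$, put
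\[ \mathsf{w}(\Gamma)=\sum_\phi\ \prod_{\text{vertices}}\vartheta(\phi_1,\phi_2)\cdot\mathrm{Res}\prod_ef_e\bigl(\tau^{\phi(e)}\exp(\phi(e)\cdot x)\bigr). \]
Here $\phi$ runs over the $\Z^r$-valued 1-cycles of $\Gamma$ whose values generate $\Z^r$, and $\phi_1,\phi_2,\phi_3$ are the outgoing values at a vertex, in cyclic order. Such a $\phi$ is an isomorphism $H^1(\Gamma;\Z)\to\Z^r$, so $\phi(e)\neq0$. We put $\mathsf w=0$ on all other graphs.

Call $e$ {\it polar} if $\tau^{\phi(e)}$ is a pole of $f_e$. If the values of $\phi$ on the polar edges do not span $\Q^r$, then the denominator of the product is constant in some direction. The product is then a derivative in that direction, and its residue is zero. Each $f_e$ has finitely many poles, so the sum over $\phi$ is finite.

Linearity, reversal, AS and Holonomy are clearly respected. In an IHX relation, the cycles $\phi$ of the three graphs correspond and have the same residue. Let $v_1,\ldots,v_4$ be their values on the four adjacent half-edges. The three products of vertex factors add up to a multiple of the Pfaffian of $(\vartheta(v_i,v_j))$, which is zero because $\sum v_i=0$. If the middle edge of one of the three graphs is a bridge, then its vertex factors vanish, in agreement with our convention. Thus $\mathsf w$ is a linear form on $\calA_{2k}(\wLambda)$.

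Take knots with Alexander polynomials $(q_it-q_i+1)((q_i-1)t-q_i)$, and let $M$ be the 0-surgery on their connected sum. Then $t$ acts on $H_1(\wM;\Q)$ with the simple eigenvalues $\tau_i^{\pm1}$. Choose curves $z_i,z_i'$ representing eigenvectors for $\tau_i,\tau_i^{-1}$. The Blanchfield form is sesquilinear and nondegenerate. So $\lk(z_i,z_i')$ has a simple pole at $\tau_i$ and no other nonzero pole, and all other pairs of these curves have linking numbers in $\Q[t^{\pm1}]$.

Take a connected trivalent graph $\Gamma$ with $2k$ vertices and no bridges. Let $e_1,\ldots,e_r$ be the edges outside a spanning tree. Form a Y-link in $M$ with one component for each vertex. Use a small Hopf linked pair of leaves for each edge of the tree, and the leaves $z_i,z_i'$ for $e_i$.

In (\ref{eq:wick}), only the gluing that gives $\Gamma$ can have $r$ polar edges. For it, only one $\phi$ contributes, namely the one for which $\phi(e_i)$ is the $i$-th basis vector, and its residue is nonzero. At each vertex $\phi_1$ and $\phi_2$ are linearly independent. Otherwise their edges would disconnect $\Gamma$, and the third edge would be a bridge. So for generic $\vartheta$, the form $\mathsf w$ is nonzero on $\sum_S(-1)^{|S|}\wz_{2k}(M_S)$, by Theorems~\ref{thm:morse} and \ref{thm:surgery}. It vanishes on the corresponding sum for any disjoint set of primes, since then no edge is polar. Hence disjoint sets of primes give linearly independent sums. \qed

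\section{Proof of Theorem~\ref{thm:GL}}

\subsection{The hyperbolic case}

Let $N$ be hyperbolic, and take $G=\pi$ and $V=V_N$. Then $V$ is a projective resolution of $\R$ over $\R\pi$, shifted down by one. For any $f:M\to N$, the classes of closed forms $p$ are therefore parametrized by $H^0(M;\R)=\R$. The markings of Theorem~\ref{thm:surgery} all correspond to the same number, so $Z_n(N_L)$ depends only on the class of the map $N_L\to N$. Moreover
\[ H^2(N\times N;\R\pi)\cong H_4(N\times N;\R\pi)=H_4(\pi;\R)=0. \]
By Lemma~\ref{lem:qis}, closed pairings of degree $0$ are exact, so $\calH_n(V)=H_0(\calB_n(V),D)$. Theorem~\ref{thm:surgery} and (\ref{eq:wick}) show that $Z_n$ vanishes on $\calF_{n+1}$, and that for every $\pi$-colored trivalent graph $\Gamma$,
\begin{equation}\label{eq:Zpsi}
Z_n\psi_n(\Gamma)=\pm[\Gamma]\in H_0(\calB_n(V),D).
\end{equation}

\begin{Lem}\label{lem:van}
The $\partial$-complex spanned by the connected graphs with free holonomy group has no homology in positive degrees.
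\end{Lem}
\begin{proof}
Fix the number $\ell$ of legs. The case $\ell=0$ is clear, so let $\ell\geq1$. Let $\calP$ be the span of the connected graphs with free holonomy group and $\ell$ numbered legs, where the legs too are colored by $\pi$, modulo reversal, AS, IHX and Holonomy. This is a right $\pi^\ell$-module, and our complex is $(\calP\otimes_{\pi^\ell}V^{\otimes\ell})_{\mathfrak{S}_\ell}$. Its homology in degree $j$ is
\[ \bigl(H_{j+\ell}(\pi^\ell;\calP)\otimes\mathrm{sgn}\bigr)_{\mathfrak{S}_\ell}. \]
For a graph, let $H_{ii'}\subset\pi$ be the set of holonomies of the paths from the end of the $i$-th leg to the end of the $i'$-th leg. The relations preserve these sets. So $\calP$ is a direct sum indexed by the families $(H_{ii'})$, and $\pi^\ell$ permutes the summands. Each orbit contains a family in which all the $H_{ii'}$ equal one finitely generated free group $H$. Its stabilizer is
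\[ \Sigma_H=\{(g_1,\ldots,g_\ell)\mid g_i\text{ normalizes }H,\ g_1H=\cdots=g_\ell H\}. \]
By Shapiro's lemma, the orbit contributes $H_{j+\ell}(\Sigma_H;\calP_H)$, where $\calP_H$ is the summand.

Suppose that $H\neq1$. A finitely generated subgroup of $\pi$ is either convex cocompact or a virtual fiber group, by the tameness and covering theorems (see \cite[Ch.~4]{AFW}). A free group is not a closed surface group, so $H$ acts cocompactly on the convex hull of its limit set. The normalizer acts properly on the same set, and so contains $H$ with finite index. Hence $H^\ell$ has finite index in $\Sigma_H$. Since $H^\ell$ has cohomological dimension $\ell$, we get $H_{j+\ell}(\Sigma_H;\calP_H)=0$ for $j>0$.

Suppose that $H=1$. Then $\Sigma_H$ is the diagonal copy of $\pi$, and it acts trivially on the space $\calP_H$ of uncolored connected graphs. The contribution is $H_{j+\ell}(N;\R)\otimes(\calP_H\otimes\mathrm{sgn})_{\mathfrak{S}_\ell}$. For $j>0$, the first factor vanishes unless $\ell\leq2$. Uncolored connected graphs with one leg are zero, and those with two legs are symmetric in the legs (\cite{Vo}). So the second factor vanishes for $\ell\leq2$.
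\end{proof}

Subgroups of free groups are free. So the graphs that have a component with non-free holonomy group span a $D$-subcomplex of $\calB_n(V)$. Let $\calB_n^{\rm free}$ be the quotient. As a $\partial$-complex, $\bigoplus_n\calB_n^{\rm free}$ is the graded symmetric algebra on the complex of Lemma~\ref{lem:van}, so it has no homology in positive degrees.

The part without legs is the subcomplex $\R\otimes\calA_n^{\rm free}$. Filtering by the number of legs, we see that the quotient by this subcomplex has $H_1=0$ for $D$. Hence $\R\otimes\calA_n^{\rm free}$ injects into $H_0(\calB_n^{\rm free},D)$. By (\ref{eq:Zpsi}), the map $Z_n\psi_n$ followed by the projection to $H_0(\calB_n^{\rm free},D)$ kills $\calA_n'$. On $\calA_n^{\rm free}$ it sends each graph to plus or minus itself, so it is an involution. This proves that $\mathrm{Ker}\,\psi_n\subset\calA_n'$.

A connected graph with $m$ vertices and $\ell$ legs has first Betti number $(m-\ell)/2+1$. So in a graph with $2k$ vertices and at least one leg, each component has first Betti number at most $k$. If all subgroups with $k$ generators are free, then $\calB_{2k}(V)/\calA_{2k}(\R\pi)$ is the quotient complex just considered. Thus all of $\calA_{2k}(\R\pi)$ injects into $\calH_{2k}(V)$, and $Z_{2k}\psi_{2k}$ is injective as before. Since $\psi_{2k}$ is onto, this proves (1).

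\subsection{Relations from families of loops}

Now let $N$ be arbitrary. Let $\gamma_s$, $s\in S^1$, be a family of loops in $N$, that is, a map $f:S^1\times S^1\to N$. At each point of the torus, the loop through that point gives an element $\gamma$ of the fundamental group based there. Let $Q$ be a finite quotient of $\pi$, and let $\pi$ act on $\Q Q$ by conjugation. We obtain a class
\[ \zeta=f_*\bigl([S^1\times S^1]\otimes(\gamma-\gamma^{-1})\bigr)\in H_2(N;\Q Q)=\bigoplus_{[q]}H_2(N_q;\Q). \]
Here $[q]$ runs over the conjugacy classes of $Q$, and $N_q$ is the covering given by the preimage of the centralizer of $q$.

\begin{Lem}\label{lem:rel}
If $\zeta\neq0$, then $\psi_6$ is not injective.
\end{Lem}
\begin{proof}
Let $\zeta_q$ be a nonzero component. The elements of $\pi$ that map to $q^{-1}$ generate a subgroup of finite index. So one of them, say $\lambda$, has intersection number $\zeta_q\cdot\lambda\neq0$ in $N_q$.

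Represent $\gamma_0$ and $\lambda$ by disjoint framed knots, and insert a small bigon in each. This gives an embedded graph $\Gamma$ that consists of two theta graphs. Move the first one twice around the family, in general position, keeping the second one fixed. It returns with an even number of extra full twists, which we remove by crossing changes in a small ball. So $\Gamma$ returns to itself after isotopies and crossing changes of edges. Sliding the Hopf linked leaves along the edges, we may assume that each crossing change involves two different Y-graphs.

We use the following result of clasper calculus (\cite[Lemma~2.6]{Me}). Let $Y_1'\cup Y_2'$ be obtained from $Y_1\cup Y_2$ by a crossing change between an edge of $Y_1$ and an edge of $Y_2$. Then surgery on $Y_1\cup Y_2$ is $Y_5$-equivalent to surgery on $Y_1'\cup Y_2'\cup C$, where $C$ is a parallel copy of the tree obtained by joining the two edges with a new edge.

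We apply this in a regular neighborhood of the two crossing Y-graphs, whose fundamental group maps trivially to $\pi$. Then we take the alternating sum over the other two Y-graphs. It follows that a crossing change at $x$ changes $[N;\Gamma]$ by $\pm\psi_6(\Gamma_x)$ modulo $\calF_7$, where $\Gamma_x$ has a new edge at $x$. Hence $\sum_x\pm\Gamma_x\in\mathrm{Ker}\,\psi_6$.

The connected terms of this sum come from the intersections of $f$ with $\lambda$. They all have the same local model. So up to a common sign, the connected part is $2\sum_x\ve_x\Gamma_x$, where $\ve_x$ is the intersection sign and the two new vertices are oriented by the directions of the loops. It suffices to show that this element is nonzero.

Let $X$ be the sum of the regular and the trivial representation of $Q$. Its character $\chi$ is $|Q|+1$ at $1$, and $1$ elsewhere. We evaluate graphs by the Lie algebra $\mathfrak{sl}(X)$ with its trace form, on which $\pi$ acts by conjugation. A bigon acts as a nonzero scalar. A loop with holonomy $g$ and one attached edge gives the vector $\pm\chi(g)(g-g^{-1})$. So the value of $\Gamma_x$ is a nonzero constant, independent of $x$, times
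\[ \chi\bigl((\gamma_x-\gamma_x^{-1})(\lambda_x-\lambda_x^{-1})\bigr)=2\chi\bigl((\gamma_x-\gamma_x^{-1})\lambda_x\bigr), \]
where the loops are based at $x$. This is $2|Q|$ times the coefficient of $\lambda_x^{-1}$ in $\gamma_x-\gamma_x^{-1}\in\Q Q$. The sum of these coefficients with the signs $\ve_x$ is $\zeta_q\cdot\lambda\neq0$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:GL}}

Let $\pi$ be infinite and $N$ not hyperbolic. We find a family and a quotient $Q$ with $\zeta\neq0$. By geometrization, either $N$ contains an essential sphere, or it is aspherical and is Seifert fibered, is a Sol manifold, or has a nontrivial JSJ decomposition. We refer to \cite{AFW} for the standard facts used below, including the residual finiteness of $\pi$.

We need one observation. Let $F\subset N$ be an essential sphere, or an incompressible torus whose group $K$ is closed in the profinite topology of $\pi$. Then the lifts of $F$ to some finite regular covering are nonseparating. Indeed, if $F$ separates, choose a finite quotient in which the groups of both sides have larger images than $K=\pi_1F$. The dual graph of the lifts of $F$ is finite and edge-transitive, and has no vertex of valence one. So every edge lies on a cycle.

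\medskip\noindent{\it Spheres and Seifert manifolds.}
In the first case, let $N_0$ be a finite regular covering with a nonseparating sphere. Any loop in $N_0$ can be swept over this sphere. In the second case, let $N_0$ be a finite regular covering that is a principal circle bundle over a surface of positive genus. Any loop can be rotated by the circle action. Put $H=H_1(N_0;\Z)/\text{torsion}$. In both cases, every loop $\gamma$ whose class lies outside a proper subspace of $H\otimes\Q$ belongs to a family that sweeps out a nonzero class $c\in H_2(N_0;\Q)$.

Let $Q_0$ be the deck group. Choose such a $\gamma$ with a nonzero class $v$ so general that $gv=\pm v$ holds for $g\in Q_0$ only if $g$ acts on $H$ as $\pm1$. Choose $m$ so large that the distinct elements $\pm gv$ remain distinct modulo $m$. Let $Q$ be the quotient of $\pi$ by the kernel of $\pi_1N_0\to H/mH$. Then $\Q[H/mH]$ is a direct summand of $\Q Q$, and the transfer of $\zeta$ to $N_0$ is
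\[ \sum_{g\in Q_0}gc\otimes\bigl([gv]-[-gv]\bigr)\in H_2(N_0;\Q)\otimes\Q[H/mH]. \]
By Poincar\'e duality, an element that acts on $H$ as $\pm1$ acts on $c$ by the same sign. So the coefficient of $[v]$ is a positive multiple of $c$, and $\zeta\neq0$.

\medskip\noindent{\it Sol manifolds and JSJ tori.}
Let $F$ be a torus fiber or a JSJ torus, and put $K=\pi_1F$. There is a primitive $\gamma\in K$ whose centralizer in $\pi$ is $K$. In the Sol case, $\pi/K$ is infinite cyclic or dihedral, and its only nontrivial elements that fix a nonzero vector of $K$ are reflections. Their mirrors accumulate only at the eigenlines of the Anosov monodromy, so we can choose $\gamma$ on no mirror.

In the JSJ case, choose $\gamma$ outside the finitely many slopes that come from fibers of the neighboring Seifert pieces. Here we include the pieces seen across a twisted $I$-bundle over the Klein bottle. Then the fixed set of $\gamma$ in the JSJ tree is the edge of $F$, together with its mirror image if $F$ bounds such an $I$-bundle. The centralizer preserves this set, so it lies in $K$ or in that Klein bottle group. In the latter $\gamma$ is not central. So the centralizer is $K$.

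Being a centralizer in a residually finite group, $K$ is closed. By the observation, there is a finite regular covering $N_0$ in which the $K$-invariant lift $F_0$ of $F$ is nonseparating. Let $N'$ be the covering with group $\pi'=K\cdot\pi_1N_0$. Then $F$ lifts to $N'$, and $[F]\neq0$ in $H_2(N';\Q)$, because its transfer is $[F_0]$.

By \cite{HWZ}, fundamental groups of compact orientable 3-manifolds are conjugacy separable. So the $\pi'$-conjugacy class of $\gamma$ is closed in $\pi$. It does not contain $g\gamma g^{-1}$ for $g\notin\pi'$, since the centralizer of $\gamma$ lies in $\pi'$. Apply this to finitely many coset representatives. We find a finite quotient $Q$ such that $N_q$ covers $N'$, where $q$ is the image of $\gamma$. Then $[F]\neq0$ in $H_2(N_q;\Q)$.

Sweep out $F$ by the loops parallel to $\gamma$. If $\gamma$ is not conjugate to $\gamma^{-1}$ in $\pi$, we may arrange by \cite{HWZ} that the same holds in $Q$. Then $\zeta_q=[F]$. If $g\gamma g^{-1}=\gamma^{-1}$, then $g$ normalizes $K$ and fixes the nontrivial element $g^2\in K$. So $g$ acts on $H_2(K;\Q)$ by $-1$, and $\zeta_q=2[F]$. In either case $\zeta\neq0$, and Lemma~\ref{lem:rel} proves (2). \qed

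\end{document}
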